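\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\nabla}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\kk}{\mathbf k}
\newcommand{\nn}{\mathbf n}

\begin{document}

\title[Graphs with zero scalar curvature]{Curvature estimates and a Bernstein theorem for graphs with zero scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth entire graph over $\R^n$, $n\le4$, with zero scalar curvature is a cylinder over a plane curve. No growth, ellipticity or pinching condition is assumed. Let $A$ be the shape operator, $H=\tr A$ and $P=H^3-\tr A^3$. From a positive function of the Gauss map and a Bochner--Simons type inequality for $\log|P|$ we derive
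$$\int_U|P|^{\frac32}|H|^{-\frac12}\eta^3\le C\int_U|H|\,|\n\eta|^3$$
on each component $U$ of $\{H\ne0\}$. We also show, in every dimension, that the integral of $|H|$ over the part of $U$ in a ball of radius $R$ is at most $C(n)R^{n-1}$.
\end{abstract}

\subjclass[2020]{53C42, 53A07, 35J60}
\maketitle

\section{Introduction}

The Bernstein problem for the mean curvature has a complete answer: entire minimal graphs over $\R^n$ are necessarily hyperplanes exactly when $n\le7$. Much less is known for the next symmetric function of the principal curvatures, the scalar curvature. Chern \cite{ch} proved that on an entire graph it cannot be bounded below by a positive constant. It vanishes on the graph of every function
\begin{equation}\label{triv}
f(x)=g(\langle a,x\rangle)+\langle b,x\rangle,\qquad a,b\in\R^n,\quad g:\R\to\R .
\end{equation}
The Bernstein problem for the scalar curvature asks whether there are other entire graphs on which it vanishes. For $n=2$ there are none, by the cylinder theorem of Hartman--Nirenberg \cite{h-n}.

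Let $M^n\to\R^{n+1}$ have zero scalar curvature, shape operator $A$ and mean curvature $H=\tr A$. Put
$$F=H\,\mathrm{Id}-A,\qquad L=\dv(F\n\,\cdot\,),\qquad P=H^3-\tr A^3 .$$
The linearization of the equation is $L+P$ \cite{re,c-y}. If $n=3$, then $P=-3K$, where $K$ is the Gauss--Kronecker curvature. When $P$ has no zeros, $L$ is elliptic. In that case we choose the normal with $H>0$ and call $M$ \emph{stable} if $\int P\eta^2\le\int\langle F\n\eta,\n\eta\rangle$ for all compactly supported $\eta$.

Alencar--do Carmo--Elbert \cite{a-c-e} asked whether $\R^4$ contains a complete stable hypersurface with zero scalar curvature and nowhere vanishing $K$. Graphs with $K\neq0$ are stable, so this question contains the elliptic case of the Bernstein problem for $n=3$. The closest results that we know are the following two; see also \cite{a-s}.

\begin{thm}[Alencar--Santos--Zhou \cite{a-s-z}]
No complete stable hypersurface of $\R^4$ has zero scalar curvature, nowhere vanishing $K$ and $\int|A|^3<\infty$.
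\end{thm}

\begin{thm}[Silva Neto \cite{sn}]
No entire graph in $\R^4$ has zero scalar curvature and satisfies $-K/H^3\ge c>0$ everywhere.
\end{thm}

The last hypothesis says that $L$ is uniformly elliptic. This is a serious restriction, since $L$ degenerates at all the solutions \eqref{triv}. We solve the Bernstein problem in $\R^4$ and in $\R^5$ with no such hypothesis.

\begin{thm}\label{A}
Let $n\le4$ and $f\in C^\infty(\R^n)$. If the graph of $f$ has zero scalar curvature, then $f$ has the form \eqref{triv}.
\end{thm}

Our method is that of Xin \cite{xin}, which extends the estimates of Schoen--Simon--Yau \cite{s-s-y}. There a positive function on the Gauss image produces a stability type inequality. A Bochner--Simons inequality converts it into an $L^p$-estimate for the second fundamental form, and Euclidean volume growth makes the estimate effective.

Two changes are needed for the scalar curvature. The norm $|A|$ cannot be estimated, because $g$ in \eqref{triv} is arbitrary. We estimate $(P/H)^{1/2}$, which vanishes exactly where $A$ has rank one. Also, the volume is replaced by the total mean curvature, which grows more slowly by one power of the radius.

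\begin{thm}\label{B}
Let $M$ be a smooth entire graph over $\R^n$, $n\ge2$, with zero scalar curvature, and let $U$ be a component of $\{H\ne0\}\subset M$. For every ball $B_R\subset\R^{n+1}$ of radius $R$,
$$\int_{U\cap B_R}|H|\le C(n)R^{n-1}.$$
\end{thm}

The curvature estimate is not restricted to graphs. Write $D_R$ for the geodesic ball of radius $R$ about a fixed point of $M$.

\begin{thm}\label{C}
Let $M^n\to\R^{n+1}$, $n\in\{3,4\}$, be a complete connected two-sided hypersurface with zero scalar curvature. Suppose that one of the following holds:
\begin{enumerate}
\item the Gauss image of $M$ lies in an open hemisphere;
\item $P$ has no zeros and $M$ is stable.
\end{enumerate}
If $\int_{U\cap D_R}|H|=O(R^3)$ as $R\to\infty$ for each component $U$ of $\{H\neq0\}$, then $M$ is a cylinder over a plane curve. In particular, case {\rm(2)} does not occur under this growth condition.
\end{thm}

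\begin{rem}
Theorem \ref{C} excludes, for example, stable hypersurfaces of $\R^4$ with zero scalar curvature, $K\ne0$, bounded mean curvature and Euclidean volume growth. We do not settle the question of \cite{a-c-e} for arbitrary stable immersions, nor the Bernstein problem for $n\ge5$. The stable cones of Barbosa--do Carmo \cite{b-c} suggest that Theorem \ref{A} fails in high dimensions.
\end{rem}

In \S2 we prove the Bochner--Simons type inequality. The Gauss map is used in \S3, where we also prove Theorem \ref{B}. The $L^p$-estimate is derived in \S4, and Theorems \ref{A} and \ref{C} are deduced in \S5. For $n=3$, Theorem \ref{A} has a short proof that avoids the algebra of \S2; see Remark \ref{short}.

\section{A Bochner--Simons type inequality}

Let $\nu$ be a unit normal, $A=-d\nu=(h_{ij})$, and let $\ka_i$ be the principal curvatures. Zero scalar curvature means $H^2=|A|^2$, so $A$ vanishes wherever $H$ does. Reversing $\nu$ changes the signs of $H$, $F$ and $P$. In this section we work where $H>0$.

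The eigenvalues $F_i=H-\ka_i$ of $F$ lie in $[0,2H]$. Moreover
\begin{equation}\label{basic}
\sum_iF_i\ka_i=0,\qquad 0\le P=\sum_iF_i\ka_i^2\le2H^3 ,
\end{equation}
and $P=0$ if and only if $A$ has rank one. If $P>0$, then $F$ is positive definite. We write $\langle Y,Z\rangle_F=\langle FY,Z\rangle$ and $|Y|_F^2=\langle Y,Y\rangle_F$.

By the Codazzi equations $h_{ijk}$ is symmetric and $\dv F=0$, so $L=F^{ij}\n_i\n_j$. Differentiating $H^2=|A|^2$ once and twice gives
\begin{equation}\label{diff}
F^{ij}h_{ijk}=0,\qquad F^{ij}h_{ijkl}=Q_{kl}:=\sum_{i,j}h_{ijk}h_{ijl}-H_kH_l .
\end{equation}

\begin{pro}
At a point where $A$ is diagonal,
\begin{equation}\label{LP}
LP+3P^2=3\sum_kF_k^2H_k^2+3\sum_{i,j,k}F_k(F_i+F_j-F_k)h_{ijk}^2 .
\end{equation}
\end{pro}

\begin{proof}
The Ricci identity and the Gauss equation give
$$Lh_{kl}=F^{ij}h_{ijkl}+\tr(FA)(A^2)_{kl}-\tr(FA^2)h_{kl}=Q_{kl}-Ph_{kl}.$$
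Applying $L$ to $P=H^3-\tr A^3$, we obtain
$$LP=3\sum_k(H^2-\ka_k^2)Q_{kk}-3P^2+6H\sum_kF_kH_k^2-3\sum_{i,j,k}F_k(\ka_i+\ka_j)h_{ijk}^2 .$$
Now use $H^2-\ka_k^2=F_k(H+\ka_k)$ and $H+\ka_k-\ka_i-\ka_j=F_i+F_j-F_k$.
\end{proof}

The next lemma takes the place of the refined Kato inequality. It concerns the components $h_{iik}$ for a fixed $k$, here $k=4$, with the normalization $H=1$.

\begin{lem}\label{alg}
There is an absolute constant $\ep>0$ with the following property. Let $\ka_1,\dots,\ka_4$ be real numbers with $\sum\ka_i=\sum\ka_i^2=1$. Put $F_i=1-\ka_i$ and suppose that $P=\sum F_i\ka_i^2>0$. On $E=\{t\in\R^4:\sum F_it_i=0\}$ define
$$\xi=\frac3P\sum_{i=1}^4F_i\ka_it_i,\qquad\zeta=\sum_{i=1}^4t_i,\qquad q=F_4(\zeta^2+t_4^2)+\sum_{i=1}^3(4F_i-F_4)t_i^2 .$$
Then
\begin{equation}\label{kato}
\frac qP\ge\frac{1+\ep}{48}\,(11\xi^2+2\xi\zeta+3\zeta^2).
\end{equation}
\end{lem}

\begin{proof}
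By continuity we may assume that $\ka_1,\ka_2,\ka_3$ are distinct. Put
$$\ka=\ka_4,\quad\phi=1-\ka>0,\quad p=\frac P\phi,\quad\theta=\frac{\ka^2}p,\quad N=5-\ka+5\ka^2>0 .$$

\emph{Step 1. The range of the parameters.}
The elementary symmetric functions of $\ka_1,\ka_2,\ka_3$ are
$$e_1=\phi,\qquad e_2=-\phi\ka,\qquad e_3=\phi(\ka^2-p/3).$$
Since $0<e_1^2-3e_2=\phi(1+2\ka)$, we have $-\frac12<\ka<1$. Write $\prod_{i<j\le3}(\ka_i-\ka_j)^2=\phi^2\delta$. The formula for the discriminant of a cubic gives
\begin{equation}\label{disc}
0<27\delta=4\phi(1+2\ka)^3-(2+5\ka+20\ka^2-9p)^2 .
\end{equation}
Also
$$2\sqrt{\phi(1+2\ka)}=\sqrt{(2+\ka)^2-9\ka^2}\le2+\ka-\frac{9\ka^2}{2(2+\ka)} .$$
Together these give $p\ge\frac{3(3+2\ka)}{2(2+\ka)}\ka^2$. Hence
\begin{equation}\label{theta}
0\le\theta\le\theta_*(\ka):=\begin{cases}4/9,&\ka\ge0,\\(4-\ka)/9,&\ka\le0,\end{cases}
\end{equation}
and in particular $p\ge2\ka^2$. Put $b=1+3\ka+6\ka^2-2p$. Expanding \eqref{disc}, one finds $4(p-2\ka^2)b=3\delta+(p+\ka)^2$. Thus $b>0$.

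\smallskip
\emph{Step 2. A lower bound for $q$.}
Define the linear forms
$$\ell_1=3\ka\zeta+(5-2\ka)t_4,\qquad\ell_2=(2+\ka)\zeta+(1-4\ka)t_4 .$$
We claim that
\begin{equation}\label{key}
\tilde q:=6Nq-3\phi\,\ell_1^2-P\ell_2^2\ge0\quad\text{on }E .
\end{equation}
The vectors
\begin{gather*}
\kk=(\ka_1,\ka_2,\ka_3,\ka),\qquad\nn=(\phi,\phi,\phi,-2-\ka),\\
\tau=(\ka_2-\ka_3,\ka_3-\ka_1,\ka_1-\ka_2,0)
\end{gather*}
lie in $E$. On them $(\ell_1,\ell_2)$ takes the values
$$\big(2\ka(4-\ka),\,2\phi(1+2\ka)\big),\qquad(-2N,0),\qquad(0,0)$$
respectively, so they form a basis. Since $\sum\ka_it_i=\zeta$ on $E$, the bilinear form associated with $q$ satisfies
\begin{equation}\label{pair}
q(\kk,t)=\tfrac43P\xi(t)-2\phi\ka t_4,\qquad q(\nn,t)=-\phi\,\ell_1(t).
\end{equation}
In particular $q(\kk)=4P-2\phi\ka^2$ and $q(\kk,\tau)^2=16\phi^2\delta$. From $\sum\tau_i^2=2(e_1^2-3e_2)$ and $\sum\ka_i\tau_i^2=e_1e_2-9e_3$ we get $q(\tau)=6\phi b$. It follows that $\tilde q(\nn,\cdot)=0$ and
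\begin{align*}
\tilde q(\tau)&=36N\phi b>0,\qquad\qquad\tilde q(\kk,\tau)^2=576N^2\phi^2\delta,\\
\tilde q(\kk)&=\phi\big[4\big(6N-\phi^2(1+2\ka)^2\big)p-12\ka^2(21-9\ka+6\ka^2)\big].
\end{align*}
Inserting \eqref{disc} and comparing the coefficients of $1,p,p^2$, we obtain
$$\tilde q(\kk)\tilde q(\tau)-\tilde q(\kk,\tau)^2=48N\phi^2(1+2\ka)^2\,\Gamma,$$
where
$$\Gamma=6P^2+(7+32\ka-9\ka^2+18\ka^3)P+3\ka^2(53\ka^2-2\ka-3).$$
It remains to show that $\Gamma\ge0$.

Suppose first that $\ka\le-\frac14$. The discriminant of $\Gamma$ as a polynomial in $P$ is
$$(1+3\ka)^2(49+154\ka-251\ka^2-60\ka^3+36\ka^4).$$
The second factor is at most $49+154\ka-212\ka^2<0$, so $\Gamma\ge0$.

Suppose next that $\ka\ge-\frac14$, and put $P'=P-2\phi\ka^2\ge0$. Then
$$\Gamma=6P'^2+(7+32\ka+15\ka^2-6\ka^3)P'+\ka^2(5+44\ka+101\ka^2+6\ka^3-12\ka^4).$$
The coefficient of $P'$ is increasing on $[-\frac14,1]$ and equals $\frac1{32}$ at $-\frac14$. The last bracket is clearly positive on $[0,1]$, and on $[-\frac14,0]$ it is at least $5+44\ka+98\ka^2>0$. This proves \eqref{key}.

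\smallskip
\emph{Step 3. Duality.}
Fix $t\in E$. For real $\alpha,\beta$ put
$$J=\tfrac43\alpha\,\xi(t)+2\beta\,\zeta(t)-\frac{q(t)}P,\qquad t'=t-\frac\alpha2\,\kk .$$
By \eqref{pair},
$$J=\Big(1+\frac\theta2\Big)\alpha^2+\alpha\beta+\frac{2\alpha\ka}p\,t_4'+2\beta\,\zeta(t')-\frac{q(t')}P .$$
On $E$ we have
$$2Nt_4=(2+\ka)\ell_1-3\ka\ell_2,\qquad2N\zeta=-(1-4\ka)\ell_1+(5-2\ka)\ell_2 ,$$
and \eqref{key} reads $q/P\ge\ell_1^2/(2Np)+\ell_2^2/(6N)$. Maximizing over the values of $\ell_1(t')$ and $\ell_2(t')$ gives
\begin{align}
2J&\le(2+\theta)\alpha^2+2\alpha\beta+\frac pN\Big(\frac{\ka(2+\ka)}p\alpha-(1-4\ka)\beta\Big)^2\notag\\
&\qquad+\frac3N\big(3\theta\alpha-(5-2\ka)\beta\big)^2\notag\\
&=4\alpha^2-4\alpha\beta+33\beta^2-\big(c_{11}\alpha^2-2c_{12}\alpha\beta+c_{22}\beta^2\big),\label{J}
\end{align}
where
\begin{align*}
Nc_{11}&=2N-3\theta(3+\ka+2\ka^2)-27\theta^2,\\
Nc_{12}&=15-5\ka+22\ka^2+4\ka^3-9\theta(5-2\ka),\\
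Nc_{22}&=33N-3(5-2\ka)^2-p(1-4\ka)^2 .
\end{align*}

\emph{Step 4. The form $(c_{ij})$ is uniformly positive.}
Since $b>0$,
$$2N(c_{22}-16)\ge19+91\ka+148\ka^2-96\ka^4 .$$
The right side is positive on $[0,1]$, and on $[-\frac12,0]$ it is at least $19+91\ka+124\ka^2>0$. Hence $c_{22}\ge16$.

We show that $G=N^2(16c_{11}-c_{12}^2)$ is positive on the compact set
$$-\tfrac12\le\ka\le1,\qquad0\le\theta\le\theta_*(\ka).$$
As $G$ is concave in $\theta$, only the endpoints need to be checked.

For $\theta=0$ we have $c_{11}=2$ and $0<c_{12}<5$, so $G>0$.

For $\ka\le0$ and $\theta=(4-\ka)/9$ we have $N\ge5$ and
$$Nc_{11}=\tfrac13(2+\ka+22\ka^2+2\ka^3)>\tfrac35,\qquad|Nc_{12}|=|-5+8\ka+20\ka^2+4\ka^3|<6 .$$
Thus $G>48-36>0$.

For $\ka\ge0$ and $\theta=4/9$ we have $Nc_{11}=\frac23(1-5\ka+11\ka^2)$ and $Nc_{12}=-5+3\ka+22\ka^2+4\ka^3$. Therefore
\begin{align*}
3G&=85-742\ka+2713\ka^2-1428\ka^3+236\ka^4-528\ka^5-48\ka^6\\
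&\ge85-742\ka+2713\ka^2-1768\ka^3 .
\end{align*}
On $[0,\frac12]$ this is at least $85-742\ka+1829\ka^2>0$. On $[\frac12,1]$ it is positive because the concave function $-742+2713\ka-1768\ka^2$ is positive at both endpoints.

By compactness and \eqref{J}, there is an absolute $\ep>0$ such that
$$\frac qP\ge\frac43\alpha\xi+2\beta\zeta-\frac{4\alpha^2-4\alpha\beta+33\beta^2}{2(1+\ep)}\qquad\text{for all }\alpha,\beta .$$
The maximum of the right side over $\alpha,\beta$ is the right side of \eqref{kato}.
\end{proof}

\begin{pro}\label{simons}
Let $n\in\{3,4\}$. On the set where $H>0$ and $P>0$, put $\xi=\n\log P$ and $\zeta=\n\log H$. Then
\begin{equation}\label{BS}
L\log P\ge-3P-|\xi|_F^2+\frac{1+\ep}{16}\big(11|\xi|_F^2+2\langle\xi,\zeta\rangle_F+3|\zeta|_F^2\big).
\end{equation}
\end{pro}

\begin{proof}
Replacing $M^3$ by $M^3\times\R$, we may assume that $n=4$. Then $\sum F_i=3H$ and $\sum F_i^2=3H^2$. If $\{i,j,k,l\}=\{1,2,3,4\}$, the six terms containing $h_{ijk}^2$ in the last sum of \eqref{LP} have total coefficient
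$$2(F_i+F_j+F_k)^2-4(F_i^2+F_j^2+F_k^2)=6\ka_l^2\ge0 .$$
Dropping these terms leaves $LP+3P^2\ge3\sum_kF_kq_k$, where
$$q_k=F_k(H_k^2+h_{kkk}^2)+\sum_{i\ne k}(4F_i-F_k)h_{iik}^2 .$$
By \eqref{diff} we have $\sum_iF_ih_{iik}=0$, and hence
$$P_k=3\sum_i(H^2-\ka_i^2)h_{iik}=3\sum_iF_i\ka_ih_{iik}.$$
After scaling to $H=1$, Lemma \ref{alg} applies to $t_i=h_{iik}$ for each $k$. Multiply the resulting inequalities by $3F_k$, add them, and use $L\log P=LP/P-|\xi|_F^2$.
\end{proof}

\begin{rem}
The choice of $\log P$ was suggested by the theorem of Gleason--Wolff \cite{g-w} that $\log|\det D^2h|$ is superharmonic for harmonic functions $h$ on $\R^3$. When $n=3$ and $K\ne0$, the support function of $M$ solves a linear equation on the sphere, and $1/K$ plays the role of its Hessian determinant.
\end{rem}

\section{Gauss maps and the total mean curvature}

Fix a unit vector $e\in\R^{n+1}$ and let $X$ be the position vector. Put $u=\langle X,e\rangle$ and $w=\langle\nu,e\rangle$. Then
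\begin{equation}\label{uw}
|\n u|^2=1-w^2,\qquad\n^2u=wA,\qquad\n w=-A\n u .
\end{equation}
Thus $\n^2w=-\n_{\n u}A-wA^2$. With \eqref{basic} and \eqref{diff} we recover the well-known identities
\begin{equation}\label{jacobi}
Lu=0,\qquad Lw+Pw=0 .
\end{equation}
If the Gauss image lies in the open hemisphere centered at $e$, then $w>0$. For any positive solution $w$ of the second equation, the vector field $\omega=-\n\log w$ satisfies
\begin{equation}\label{omega}
\dv(F\omega)=P+|\omega|_F^2 .
\end{equation}

For the rest of this section $M$ is the graph of $f\in C^\infty(\R^n)$, the vector $e$ is vertical and $\nu$ points upward. We identify $M$ with $\R^n$ and write $d\mu$ for its volume element. Then
\begin{equation}\label{graph}
w=(1+|Df|^2)^{-\frac12},\qquad w\,d\mu=dx,\qquad H=\dv_{\R^n}(wDf).
\end{equation}

The mean curvature may change sign, as \eqref{triv} shows. The following lemma isolates one component of $\{H\ne0\}$. The use of Sard's theorem on the set of flat points goes back to Sacksteder \cite{sa}; see also Huang--Wu \cite{h-w}.

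\begin{lem}\label{ext}
Let $U$ be a component of $\{H\ne0\}$. There is $\tilde f\in C^{2,1}_{\rm loc}(\R^n)$ with $\tilde f=f$ on $U$ and $D^2\tilde f=0$ outside $U$.
\end{lem}

\begin{proof}
On $\partial U$ we have $H=0$, hence $A=0$ and $D^2f=0$. Let $V$ be a component of $\R^n\setminus\overline U$. The closed sets $\overline V$ and $\R^n\setminus V$ are connected and cover $\R^n$. Since $\R^n$ is unicoherent, their intersection $\partial V\subset\partial U$ is connected.

Every point of $\partial V$ is critical for $\partial_if$. By Sard's theorem the connected set $\partial_if(\partial V)$ has measure zero, so it is a point. Thus $Df$ equals a constant $a$ on $\partial V$. The same argument applies to $f-\langle a,x\rangle$. Hence there is an affine function $l_V$ with $f=l_V$ and $Df=Dl_V$ on $\partial V$.

Define $(\tilde f,Y)=(f,Df)$ on $\overline U$ and $(\tilde f,Y)=(l_V,Dl_V)$ on each $V$. A segment that starts in $V$ and ends outside $V$ meets $\partial V$. Cutting segments at such points shows that $\tilde f$ and $Y$ are locally Lipschitz. The same is true of $1_UD^2f$. Two Lipschitz functions that agree on a set have the same derivative almost everywhere on that set. Therefore $D\tilde f=Y$ and $DY=1_UD^2f$ almost everywhere, and the lemma follows.
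\end{proof}

\noindent{\bf Proof of Theorem \ref{B}}
\medskip

We may assume that $H>0$ on $U$ and that $B_R$ is centered at the origin. Replace $f$ by $\tilde f$. Then $H\ge0$ everywhere, and \eqref{uw} and \eqref{graph} still hold. The vector field $F\n u$ is locally Lipschitz, divergence free on $U$, and zero outside $U$. So $Lu=0$ holds weakly. Below $C$ depends only on $n$.

Since $|wDf|\le1$, the divergence theorem and \eqref{graph} give
\begin{equation}\label{Hdx}
\int_{\{|x|\le2R\}}H\,dx\le CR^{n-1}.
\end{equation}
Choose a smooth function $\eta(x)\in[0,1]$ that equals $1$ for $|x|\le R$, vanishes for $|x|\ge2R$, and satisfies $R|D\eta|+R^2|D^2\eta|\le C$. Choose a smooth function $\chi=\chi(u)$ with
$$\chi'=1\ \text{on }[-R,R],\qquad0\le\chi'\le1,\qquad|\chi|\le2R,\qquad|\chi''|\le C/R .$$
By \eqref{uw},
\begin{equation}\label{split}
H=w^2H-\langle\n w,\n u\rangle+|\n u|_F^2 .
\end{equation}
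We integrate each term against $\chi'\eta\,d\mu$.

The first term contributes at most $\int H\eta\,dx\le CR^{n-1}$. For the second, integration by parts and $\Delta u=wH$ give
\begin{align*}
-\int\langle\n w,\n u\rangle\chi'\eta\,d\mu
&=\int\big(\chi'\eta\,wH+\chi''\eta|\n u|^2+\chi'\langle\n\eta,\n u\rangle\big)\,dx\\
&\le CR^{n-1}.
\end{align*}
For the third we use $Lu=0$ and $F\n u=H\n u+\n w$:
\begin{align*}
\int|\n u|_F^2\,\chi'\eta\,d\mu
&=-\int\chi\,\langle H\n u+\n w,\n\eta\rangle\,d\mu\\
&=-\int\chi H\langle\n u,\n\eta\rangle\,d\mu+\int\big(\chi'\langle\n u,\n\eta\rangle+\chi\Delta\eta\big)\,dx .
\end{align*}
The Euclidean gradient $D\eta$ is orthogonal to $e$, so $\langle\n u,\n\eta\rangle=-w\langle\nu,D\eta\rangle$. Also $|\Delta\eta|\le n|D^2\eta|+H|D\eta|$. Hence the last line is at most
$$C\int\big(RH|D\eta|+|D\eta|+R|D^2\eta|\big)\,dx\le CR^{n-1}$$
by \eqref{Hdx}. Since $\chi'\eta=1$ on $M\cap B_R$, the theorem follows from \eqref{split}.
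\qed

\section{$L^p$-Curvature estimates}

We now combine \eqref{BS} with \eqref{omega}. The result is an $L^3$-estimate for $(P/H)^{1/2}$ with respect to the measure $|H|\,d\mu$.

\begin{thm}\label{Lp}
Let $M^n\to\R^{n+1}$, $n\in\{3,4\}$, be a two-sided hypersurface with zero scalar curvature. Suppose that $Lw+Pw=0$ has a smooth positive solution on $M$. Let $U$ be a component of $\{H\ne0\}$. For every Lipschitz function $\eta\ge0$ with compact support in $M$,
\begin{equation}\label{L3}
\int_U|P|^{\frac32}|H|^{-\frac12}\eta^3\le C\int_U|H|\,|\n\eta|^3,
\end{equation}
where $C$ is an absolute constant.
\end{thm}

\begin{proof}
Choose the normal so that $H>0$ on $U$, and put $\Psi=(P/H)^{1/2}\le\sqrt2\,H$. On $U\cap\{P>0\}$ let $\xi,\zeta$ be as in Proposition \ref{simons}, and set
$$z=\n\log\Psi=\tfrac12(\xi-\zeta),\qquad Z=\xi+\gamma\omega ,$$
with a constant $\gamma>3$ to be chosen. By \eqref{omega},
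\begin{align*}
\Psi^{-1}\dv(\Psi FZ)&=L\log P+\gamma P+\gamma|\omega|_F^2+\langle z,\xi+\gamma\omega\rangle_F\\
&=L\log P+\gamma P+\langle z,\xi\rangle_F-\frac\gamma4|z|_F^2+\gamma\Big|\omega+\frac z2\Big|_F^2 .
\end{align*}
Observe that
$$|\xi|_F^2-\langle z,\xi\rangle_F+\frac34|z|_F^2=\frac1{16}\big(11|\xi|_F^2+2\langle\xi,\zeta\rangle_F+3|\zeta|_F^2\big)=:\mathcal N,$$
and that $\mathcal N\ge\frac18(|\xi|_F^2+|\zeta|_F^2)$. So \eqref{BS} yields
$$\Psi^{-1}\dv(\Psi FZ)\ge(\gamma-3)P+\ep\mathcal N-\frac{\gamma-3}4|z|_F^2+\gamma\Big|\omega+\frac z2\Big|_F^2 .$$
Fix $\gamma=3+\ep/2$. Since $|z|_F^2\le\frac12(|\xi|_F^2+|\zeta|_F^2)$ and $Z=\xi-\frac\gamma2z+\gamma(\omega+\frac z2)$, there is an absolute constant $c>0$ with
\begin{equation}\label{divZ}
\dv(\Psi FZ)\ge c\,\Psi\big(P+|Z|_F^2\big)\qquad\text{on }U\cap\{P>0\}.
\end{equation}

Next we cut off the zeros of $P$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $s>0$ put $\chi_s=\chi(P/s)$. Because $P=0$ on $\partial U$, the restriction of $\chi_s\eta^3$ to $U$ has compact support in $U\cap\{P>0\}$. Multiplying \eqref{divZ} by it and integrating by parts gives
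\begin{align*}
c\int_U\chi_s\eta^3\Psi\big(P+|Z|_F^2\big)\le{}&-3\int_U\chi_s\eta^2\Psi\langle Z,\n\eta\rangle_F\\
&-\int_U\frac Ps\,\chi'\Big(\frac Ps\Big)\eta^3\Psi\langle\xi,Z\rangle_F .
\end{align*}
We have $-\langle\xi,Z\rangle_F\le\frac{\gamma^2}4|\omega|_F^2$, and $\Psi|\omega|_F^2$ is bounded on $U\cap\operatorname{supp}\eta$. So the last term is at most a constant times the volume of $\{s\le P\le2s\}\cap\operatorname{supp}\eta$, which tends to $0$ as $s\to0$. We apply Young's inequality to the other term, let $s\to0$, and use $F\le2H\,\mathrm{Id}$. Since $P=H\Psi^2$, this gives
$$\int_UH\Psi^3\eta^3\le C\int_UH\Psi\eta\,|\n\eta|^2\le C\Big(\int_UH\Psi^3\eta^3\Big)^{\frac13}\Big(\int_UH|\n\eta|^3\Big)^{\frac23}.$$
All the integrals are finite, and \eqref{L3} follows.
\end{proof}

\section{Proof of the main results}

\noindent{\bf Proof of Theorem \ref{C}}
\medskip

In case (1), \eqref{jacobi} provides a positive solution of $Lw+Pw=0$. In case (2), $L$ is elliptic and $M$ is noncompact, since a compact hypersurface has a point of positive scalar curvature. A positive solution then exists by the standard argument of Fischer-Colbrie--Schoen \cite{f-s}: solve the Dirichlet problem with boundary value $1$ on an exhaustion, normalize at one point, and pass to the limit with the Harnack inequality. Thus Theorem \ref{Lp} applies in both cases.

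Let $r$ be the distance from the fixed point of $M$. For large $R$ take
\begin{equation}\label{log}
\eta=\min\Big\{1,\ \Big(2-\frac{\log r}{\log R}\Big)_+\Big\}.
\end{equation}
The region $R\le r\le R^2$ is covered by $O(\log R)$ dyadic annuli. By the growth hypothesis, the integral of $|H|r^{-3}$ over the part of $U$ in each of them is bounded. Hence \eqref{L3} gives
$$\int_{U\cap D_R}|P|^{\frac32}|H|^{-\frac12}\le\frac C{(\log R)^2},$$
with $C$ independent of $R$. Letting $R\to\infty$, we find that $P=0$ on $U$.

So $A$ has rank one on every component of $\{H\ne0\}$, and $A=0$ elsewhere. By the Gauss equation $M$ is flat. A complete flat hypersurface of Euclidean space is a cylinder over a plane curve \cite{h-n}.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{A}}
\medskip

For $n\le2$ the graph is flat, so let $n\in\{3,4\}$. An entire graph is complete, and its Gauss image lies in an open hemisphere. The geodesic ball $D_R$ lies in a Euclidean ball of radius $R$. Theorem \ref{B} therefore gives
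$$\int_{U\cap D_R}|H|\le CR^{n-1}=O(R^3)$$
for each component $U$ of $\{H\ne0\}$. By Theorem \ref{C} the graph is a cylinder over a plane curve.

Thus for all $n\le4$ the graph is invariant under translation by an $(n-1)$-dimensional subspace $W$. This subspace does not contain the vertical direction, so $W=\{(x,\langle b,x\rangle):\langle a,x\rangle=0\}$ for some unit vector $a$ and some $b\in\R^n$. Then $f(x)-\langle b,x\rangle$ depends only on $\langle a,x\rangle$, which is \eqref{triv}.
\qed

\begin{rem}\label{short}
For $n=3$, Theorem \ref{A} follows from \S3 alone. Let $H>0$ on $U$. The vector field $1_UF\omega$ is locally Lipschitz. Multiplying \eqref{omega} by $\eta^2$ and integrating over $U$ gives
$$\int_UP\eta^2\le\int_U|\n\eta|_F^2\le2\int_UH|\n\eta|^2 .$$
By Theorem \ref{B}, the right side is $O(1/\log R)$ for the function \eqref{log}. Hence $P=0$ on $U$, and we conclude as before.
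\end{rem}

\end{document}
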